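# Insertion–Deletion Channels With an Oblivious Adversary: Feasibility and Capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a channel in which an adversary deletes up to $\delta n$ of the $n$ transmitted symbols and inserts up to $\gamma n$ symbols of its choice. The adversary knows the code and the message, but not the encoder's private randomness. The sender and receiver share no randomness. We show that, over every alphabet, positive rates are possible if and only if $\delta+\gamma<1$. The codes are explicit, binary, and can be encoded and decoded in polynomial time. For binary list decoding, we find the exact threshold for each list size when deletions are frequent. Finally, we show that the binary capacity with deletions alone is $(1-\delta)/\log^{\Theta(1)}\frac1{1-\delta}$ as $\delta\to1$. Thus, unlike oblivious bit flips, oblivious deletions can be strictly more harmful than random ones.

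## I. Introduction

Storage media such as DNA, and links with unreliable timing, lose some symbols and acquire spurious ones. The mechanism behind these errors is hard to model, but it does not study the data in order to defeat the code. This leads to the question of this paper: how many insertions and deletions can be corrected if we assume only that they are chosen without seeing the codeword?

We consider an *oblivious* adversary, which fixes up to $\delta n$ deletions and $\gamma n$ insertions in advance. For bit flips this model is well understood. An oblivious adversary who flips a fraction $p<1/2$ of the bits leaves the capacity of the binary symmetric channel [2], and efficient codes attain it [3].

For deletions alone, Guruswami and Li [4] proved that binary codes of positive rate exist for every $\delta<1$. Their theorem is existential, and it leaves three questions which, as far as we know, have remained open.

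1. Which pairs $(\delta,\gamma)$ allow a positive rate?
2. Can this limit be reached by explicit, efficiently decodable codes, even for $\gamma=0$?
3. Do oblivious deletions leave the same capacity as independent random deletions, namely $\Theta(1-\delta)$ [5]?

We answer all three. The following example shows the mechanism at zero rate.

**Example 1.** For message 1, send independent fair bits. For message 2, send independent fair bits, each repeated $n^{2/3}$ times. The receiver cuts the output into windows of length $n^{1/3}$ and adds up the absolute differences between the numbers of ones and zeros. Suppose $k$ symbols are kept and $i$ are inserted. Under message 1 the kept bits nearly cancel, so the total is at most $i+o(n)$ with high probability. Under message 2 the kept bits in most windows share a value unknown to the adversary, so the total is at least $k-o(n)$. Comparing the total with half the output length therefore succeeds when $\gamma<1-\delta$.

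Our notion of a spoof comes from the work of Sangwan, Bakshi, Dey and Prabhakaran [1] on identifying the adversary in a byzantine multiple access channel. There the only obstacle is *spoofing*: the adversary runs an honest encoder on messages of its own, so that different assignments of the honest role produce the same output. When spoofing is impossible, their decoder keeps a candidate only if it can account for its rivals as part of an attack. A disambiguity lemma shows that conflicting candidates cannot all do so.

The output of our channel interleaves an honest stream with an adversarial one, and the receiver must decide which is which. Our decoder's task therefore resembles theirs. Joint types do not apply here, because each candidate aligns with the output in its own way. We use a score that needs only a coarse alignment.

**Related works.** Symmetrization and the testing of rival codewords go back to Csiszár and Narayan [2]. List versions for memoryless channels appear in [6], [7], and [8] surveys the byzantine models. Con and Li [9] treat a constant number of oblivious deletions.

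Words oscillating at widely separated scales were introduced by Bukh and Ma [10] and used for deletion codes in [4], [11], [12]. Guruswami, Haeupler and Shahrasbi [12] analysed them with a martingale across scales. We give such words private random values and compare the martingale with a binomial sum. Our outer code follows [13]–[15]. The entropy increment in our outer bound is of the kind used in regularity lemmas for words [16], [17]. Our inner bound borrows hidden control blocks from [3], and uses Ahlswede's randomness reduction [18] as in [1].

**Summary of contributions.**

- Communication is feasible exactly when $\delta+\gamma<1$, and then with explicit efficient codes (Theorem 1).
- For binary codes with list size $L$, we determine the threshold when $\delta$ is large. It grows like $\sqrt L$ (Theorem 2).
- We determine the oblivious deletion capacity up to a polylogarithmic factor and separate it from the random deletion capacity (Theorems 4 and 5).

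## II. System Model

**Notation.** We write $[n]=\{1,\dots,n\}$ and $u^+=\max(u,0)$. The logarithm $\log$ is to base 2, and $h$ is the binary entropy function. The length of a word $y$ is $|y|$, and $\mathrm{LCS}(x,y)$ is the length of a longest common subsequence.

Fix a finite alphabet $\Sigma\supseteq\{0,1\}$, $0\le\delta<1$ and $\gamma\ge0$. An *attack* $s$ consists of a set of kept positions in $[n]$ and words $v_0,\dots,v_n\in\Sigma^*$. On input $x\in\Sigma^n$ the output is
$$s(x)=v_0\,x_1'\,v_1\cdots x_n'\,v_n,$$
where $x_i'=x_i$ if $i$ is kept and $x_i'$ is empty otherwise. The attack is *admissible* if it deletes at most $\lceil\delta n\rceil$ positions and $\sum_i|v_i|\le\lceil\gamma n\rceil$.

**Definition 1 (Code).** A code with $M$ messages and list size $L$ has a privately randomized encoder $\mathsf{Enc}:[M]\to\Sigma^n$ and a decoder $\phi$ that maps each word to a set of at most $L$ messages. Its probability of error is
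$$P_e=\max_{s\text{ admissible}}\ \max_{m\in[M]}\ \Pr\big[m\notin\phi(s(\mathsf{Enc}(m)))\big].$$
Replacing the maximum over $m$ by an average gives $\bar P_e$.

**Definition 2 (Capacity).** $C_L(\delta,\gamma)$ is the supremum of $\liminf\frac1n\log M$ over sequences of codes with list size $L$ and $P_e\to0$. We write $C=C_1$.

**Remark 1.** Our converses hold for $\bar P_e$. Our achievable rates also hold for deterministic codes under $\bar P_e$. To see this, freeze an independent sample of $\mathsf{Enc}(m)$ for each $m$. For a fixed attack, the average error exceeds $P_e+1/n$ with probability at most $e^{-2M/n^2}$, and there are only $2^{O(n)}$ admissible attacks.

## III. Feasibility of Communication

**Definition 3 (Spoof).** Given a code, let $M_0,\dots,M_L$ be independent uniform messages with independent encodings $X_0,\dots,X_L$. A *spoof of order $L$* is a tuple of attacks $s_0,\dots,s_L$ in which $s_\ell$ is a function of the codewords other than $X_\ell$. It *succeeds* if all the attacks are admissible and
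$$s_0(X_0)=s_1(X_1)=\dots=s_L(X_L).$$

After a successful spoof, any of the $L+1$ codewords could be the honest one. The simplest spoof keeps a prefix of the codeword and writes an equally long prefix of another codeword beside it. This requires $\gamma\ge1-\delta$. Our first result shows that a good code defeats every cheaper attack.

**Theorem 1.** *For every alphabet, $C(\delta,\gamma)>0$ if and only if $\delta+\gamma<1$. If $\delta+\gamma\ge1$, every code with $M\ge2$ and $L=1$ has $\bar P_e\ge1/4$. If $\delta+\gamma<1$, there are binary codes of positive rate with $P_e=e^{-\Omega(n)}$ that can be constructed, encoded and decoded in polynomial time.*

For list size $L$, writing $L$ false prefixes suggests the threshold $\gamma=L(1-\delta)$. Against binary codes, the adversary can do better by combining its false codewords. Define
$$\kappa_L(p)=\max_{0\le a\le L}\binom La p^a(1-p)^{L-a},\qquad \kappa_L=\min_{0\le p\le1}\kappa_L(p).$$
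Thus $\kappa_1=\frac12$, $\kappa_2=\frac49$, $\kappa_3=\frac38$, and $\kappa_L=\Theta(L^{-1/2})$.

**Theorem 2.** *Let $\Sigma=\{0,1\}$ and $\gamma_L=(1-\delta)(1/\kappa_L-1)$.*

*(a) If $\gamma<\gamma_L$, then $C_L(\delta,\gamma)>0$, with the efficiency and error guarantees of Theorem 1.*

*(b) If $\gamma>\gamma_L$ and $\delta>1-\kappa_L$, then $C_L(\delta,\gamma)=0$.*

The converses are proved in Appendix A and achievability in Appendix B. Informally, the code works as follows. An outer codeword assigns a scale to each block of the transmission. The block is filled with private random bits, each repeated for a time set by that scale.

A candidate message *explains* the output by proposing a coarse alignment and values for its private bits. The correlation of this proposal with the output counts the symbols that the candidate can claim. All other symbols are charged to the adversary. The true message can claim nearly all the kept symbols. Proposals at different scales are martingale differences, which limits their combined claims. For $L=1$, a rival's claim must essentially fit inside what the candidate has charged to the adversary. A candidate that claims a clear majority has therefore accounted for every rival.

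## IV. Comparison With Related Models

**Omniscient adversary.** If the adversary sees the codeword, the binary threshold for $\delta+\gamma$ under unique decoding is unknown. It is at least $\sqrt2-1$ [11] and less than $1/2$ [17]. With lists, the feasible region is $\gamma+2\delta<1$ [12]. The region $\delta+\gamma<1$ is approached only as the alphabet grows [13]. Theorem 1 attains all of it with two letters.

**Shared randomness.** A secret key removes the threshold.

**Proposition 3.** *If the sender and receiver share randomness unknown to the adversary, positive rates are achievable for every $\delta<1$ and every $\gamma$.*

*Proof.* Since $\kappa_L\to0$, Theorem 2(a) gives a positive-rate list code with $M$ messages and constant $L$. Embed $\lfloor\sqrt M\rfloor$ messages in $[M]$ by a shared uniformly random injection. Given the transmitted index, each other index lies in the image with probability at most $M^{-1/2}$. Intersecting the list with the image thus adds at most $LM^{-1/2}$ to the error. ∎

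## V. Capacity

In this section $\Sigma=\{0,1\}$, $\gamma=0$ and $\epsilon=1-\delta$. The channel that deletes each bit independently with probability $\delta$ has capacity at least $\epsilon/9$ [5].

### A. Inner bound

**Theorem 4 (Inner bound).** *For all sufficiently small $\epsilon$,*
$$C(1-\epsilon,0)\ \ge\ \frac{\epsilon}{\log^8(1/\epsilon)}.$$

The proof is in Appendix D. It interleaves a randomized code with a codeword from Theorem 1 that carries the key. The key decoder sees the data as insertions, so the proof uses Theorem 1 with $\gamma>0$.

### B. Outer bound

**Theorem 5 (Outer bound).** *Let $\epsilon\le1/8$ and $J=\lfloor\log(1/\epsilon)\rfloor-1$. Then, even with shared randomness,*
$$C(1-\epsilon,0)\ \le\ \epsilon\,\frac{2\lceil\log J\rceil+1}{J}.$$

*Proof.* Let $X$ be the codeword of a uniform message, and put $d=\lceil\log J\rceil$. Use only the first $n'$ positions, where $n'$ is the largest multiple of $2^{J+d}$ not exceeding $n$. For an interval $c$, let $\mu_c$ be the fraction of ones of $X$ in $c$.

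Let $H_j$ be the average of $\mathbb E\,h(\mu_c)$ over the dyadic intervals of length $2^j$. By concavity, $0=H_0\le H_1\le\dots\le H_{J+d}\le1$. Hence some multiple $j\in[0,J]$ of $d$ satisfies $H_{j+d}-H_j\le d/J$.

Call the dyadic intervals of length $2^j$ *cells*, and those of length $2^{j+d}$ *groups*. For a group $G$, put
$$D_G=\mathbb E\,h(\mu_G)-2^{-d}\sum_{\text{cells }c\subset G}\mathbb E\,h(\mu_c).$$
These numbers have average at most $d/J$. Select the $\lceil\epsilon n/2^d\rceil$ groups with the smallest $D_G$. There are enough groups for large $n$, because $2^j\le1/(2\epsilon)$.

The adversary keeps one uniformly random position from each cell of each selected group, independently, and deletes everything else. This attack is admissible. Given $X$, the output bits are independent with means $\mu_c$.

Let $Y_G$ be the output from $G$, and let $W$ be its Hamming weight. Describing $W$ and then the word of that weight gives
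$$H(Y_G)\le d+1+2^d\,\mathbb E\,h(W/2^d)\le d+1+2^d\,\mathbb E\,h(\mu_G),$$
where the last step is Jensen's inequality given $X$. Therefore
$$I(X;Y)\le\sum_{G\text{ selected}}\big(d+1+2^dD_G\big)\le\big(\epsilon n+2^d\big)\Big(\frac{d+1}{2^d}+\frac dJ\Big).$$
The message and any shared key affect $Y$ only through $X$. Fano's inequality and $2^d\ge J$ complete the proof. ∎

**Corollary 6.** *As $\epsilon\to0$, $C(1-\epsilon,0)=\epsilon/\log^{\Theta(1)}(1/\epsilon)$. The ratio of the oblivious deletion capacity to the random deletion capacity tends to zero.*

## VI. Summary and Discussions

Spoofing is the only obstacle to unique decoding against oblivious insertions and deletions, and efficient binary codes work whenever it is unaffordable. The capacity nevertheless falls below that of random deletions when $\delta$ is close to one, because the adversary can sample at a scale where the code carries little information.

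Several questions remain. Theorems 4 and 5 do not determine the power of the logarithm, and the codes of Theorem 4 are not efficient. For $L\ge2$, we have not determined the threshold when $\delta\le1-\kappa_L$ or when the alphabet is larger.

## Appendix A: Converses of Theorems 1 and 2

**Lemma 7.** *If a code with list size $L$ has a spoof of order $L$ that succeeds with probability $\beta$, then*
$$(L+1)\bar P_e\ \ge\ \beta-\binom{L+1}2\frac1M.$$

*Proof.* With probability at least the right side, the spoof succeeds and the messages are distinct. The list for the common output then omits some $M_\ell$. For each $\ell$, the attack $s_\ell$ is independent of $(M_\ell,X_\ell)$. So the probability that $s_\ell$ is admissible and $M_\ell\notin\phi(s_\ell(X_\ell))$ is at most $\bar P_e$. Sum over $\ell$. ∎

**Converse of Theorem 1.** Let $k=n-\lceil\delta n\rceil\le\gamma n$. Both attacks keep the first $k$ positions. Attack $s_0$ appends the first $k$ symbols of $X_1$, and $s_1$ prepends the first $k$ symbols of $X_0$. This spoof always succeeds, so $\bar P_e\ge\frac12(1-1/M)\ge\frac14$. ∎

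**Proof of Theorem 2(b).** The hypotheses allow us to choose $\tau\in(0,1)$ and $\xi>0$ with
$$(\kappa_L-\xi)\tau>1-\delta,\qquad(1-\kappa_L+\xi)\tau<\gamma.\tag{1}$$
Let $\mathcal I=[\lfloor\tau n\rfloor]$, let $X$ be the codeword of a uniform message, and fix an integer $T$ with $L/(\xi^2\sqrt T)\le1/(2L+2)$.

We first weaken the correlations in $X$ by a standard conditioning argument [19]. For independent uniform $i,i_1,\dots,i_T\in\mathcal I$, the chain rule gives
$$\sum_{t=1}^{T}\mathbb E\,I\big(X(i);X(i_t)\mid X(i_1),\dots,X(i_{t-1})\big)\le1.$$
So there is a set $\mathcal A$ of fewer than $T$ positions for which $I(X(i);X(i')\mid X(\mathcal A))$ has average at most $1/T$ over $i,i'\in\mathcal I$. By Markov's inequality, some value of $X(\mathcal A)$ has probability at least $2^{-T}$ and conditional average at most $2/T$. Let $P$ be the law of $X$ given this value. Pinsker's and Jensen's inequalities give
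$$\mathbb E_{i,i'}\,d_{TV}(P_{ii'},P_i\times P_{i'})\le T^{-1/2}.\tag{2}$$

Let $a_i$ be a mode of the binomial distribution with parameters $L$ and $P_i(1)$. Attack $s_\ell$ deletes all positions outside $\mathcal I$. At $i\in\mathcal I$ it counts the ones among the other $L$ codewords. If the count equals $a_i$, it keeps the position. If the count is larger it replaces the symbol by 1, and if smaller, by 0. Whichever codeword is honest, the $i$-th output is
$$\mathbf 1\{X_0(i)+\dots+X_L(i)>a_i\}.$$

With probability at least $2^{-T(L+1)}$, all the codewords take the chosen value on $\mathcal A$. Given this, they are independent with law $P$. Each position of $\mathcal I$ is then kept by $s_\ell$ with probability at least $\kappa_L$. The covariance of the events that $i$ and $i'$ are kept is at most $L\,d_{TV}(P_{ii'},P_i\times P_{i'})$. By (2), the kept fraction of $\mathcal I$ has variance at most $L/\sqrt T$.

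By Chebyshev's inequality, all $L+1$ kept fractions are at least $\kappa_L-\xi$ with conditional probability at least $1/2$. By (1), all the attacks are then admissible for large $n$. Lemma 7 with $\beta\ge2^{-T(L+1)-1}$ bounds $\bar P_e$ away from zero whenever $M\to\infty$. ∎

## Appendix B: Achievability in Theorems 1 and 2

It suffices to prove Theorem 2(a). Its case $L=1$ gives Theorem 1 for two letters. Over a larger alphabet, the decoder first changes every other letter to 0. We use the following lemma, proved in Appendix C.

**Lemma 8 (Codebook lemma).** *For all $A\ge1$ and $0<\eta<1$ there are $K$ and $\rho>0$ with the following property. For all large $N$ there is a code in $[K]^N$ with at least $2^{\rho N}$ words, constructible and encodable in polynomial time, such that:*

*(a) distinct codewords have $\mathrm{LCS}\le\eta N$;*

*(b) given a word $v$ with $|v|\le AN$, all codewords $c$ with $\mathrm{LCS}(v,c)\ge\eta N$ can be found in polynomial time.*

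**Parameters.** Choose a rational $p\in(0,1)$ such that $\kappa=\kappa_L(p)$ satisfies
$$\Delta:=(1-\kappa)(1-\delta)-\kappa\gamma>0.$$
Put
$$\sigma=p(1-p),\qquad c_0=(1+\gamma)(4+1/\sigma),\qquad\theta=\frac{\Delta}{4(1+\gamma)}.$$
Fix an integer $r\ge4(c_0+(L+1)^2)/\Delta$. Apply Lemma 8 with $\eta=r^{-2}$ and $A=(1+\gamma)r/(\theta^2\sigma)$ to obtain $K$. Finally set
$$w_j=r^{4j}\ \ (0\le j\le K),\qquad T_j=r\,w_{j-1}\ \ (1\le j\le K),\qquad B=r\,w_K.$$

By enlarging $\delta$ and $\gamma$ slightly at the outset, we may drop the ceilings in the budgets and assume $n=NB$. Other lengths are padded with zeros, which we count as insertions. An admissible attack that keeps $k$ symbols then gives an output $y$ with
$$k\ge\kappa|y|+\Delta n,\qquad|y|\le(1+\gamma)n.\tag{3}$$

**Encoding.** Let $c\in[K]^N$ be the outer codeword of the message. Divide $[n]$ into $N$ *blocks* of length $B$. Divide block $i$ into *cells* of length $T_{c_i}$. Fill each cell with copies of its own independent Bernoulli($p$) bit.

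**Decoding.** Cut the output into consecutive intervals of length $w_j$, called *$j$-windows*. These partitions are nested. The complete $K$-windows are called *frames*.

A *$j$-proposal* on a frame $F$ is a function $g:F\to[-p,1-p]$ that is constant on each $(j-1)$-window and sums to zero on each $j$-window. Define
$$S_j(F)=\frac1\sigma\max_{j\text{-proposals }g}\ \sum_{t\in F}g(t)\,y_t.$$

An *alignment* is a nondecreasing map $\pi$ from a subset of the frames to $[N]$ that takes each value at most $r^2$ times. The *score* of an outer codeword $c$ is
$$S(c)=\max_\pi\sum_F S_{c_{\pi(F)}}(F).$$
The decoder lists the messages with
$$S(c)\ge\kappa|y|+\Delta n/2.\tag{4}$$

**Lemma 9 (Disambiguity).** *For every binary word $y$, frame $F$ and set $\mathcal J\subseteq[K]$:*

*(a) $0\le S_j(F)\le|F|$ for every $j$;*

*(b) $\sum_{j\in\mathcal J}S_j(F)\le|F|\sqrt{|\mathcal J|/\sigma}$;*

*(c) $\sum_{j\in\mathcal J}S_j(F)\le(L+1)\kappa|F|$ if $|\mathcal J|\le L+1$.*

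*Proof.* Take maximizing proposals $g_j$, and let $t$ be uniform in $F$. All $g_{j'}$ with $j'>j$ are constant on $j$-windows, where $g_j$ has mean zero. So the $g_j(t)$, in decreasing order of $j$, are martingale differences with values in $[-p,1-p]$.

For a convex function $\psi$ and a mean-zero variable $G\in[-p,1-p]$, we have $\mathbb E\psi(u+G)\le\mathbb E\psi(u+Z-p)$, where $Z$ is Bernoulli($p$). The right side is again convex in $u$. Apply this to the differences one at a time, starting with the last. Since $y_t\in\{0,1\}$,
$$\frac{\sigma}{|F|}\sum_{j\in\mathcal J}S_j(F)\le\mathbb E\Big(\sum_{j\in\mathcal J}g_j(t)\Big)^+\le\mathbb E\Big(\sum_{j\in\mathcal J}(Z_j-p)\Big)^+,\tag{5}$$
with independent Bernoulli($p$) variables $Z_j$.

For $|\mathcal J|=1$ the right side equals $\sigma$. Since $g=0$ is a proposal, this proves (a). In general it is at most $\sqrt{|\mathcal J|\sigma}$, which proves (b).

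The right side of (5) is nondecreasing in $|\mathcal J|$ by Jensen's inequality. For $L+1$ terms and $a=\lfloor(L+1)p\rfloor$, it equals
$$(L+1)\,\mathbb E\big[(Z_0-p)\mathbf 1\{Z_0+\dots+Z_L>a\}\big]=(L+1)\,\sigma\Pr[Z_1+\dots+Z_L=a].$$
This is at most $(L+1)\sigma\kappa$, which proves (c). ∎

**The list has at most $L$ entries.** Suppose $L+1$ codewords satisfy (4), and fix optimal alignments for them. A frame is a *collision* if two of them assign it the same letter.

Consider the collisions of one pair $c,c'$ from left to right. The index pairs $(\pi(F),\pi'(F))$ are nondecreasing, and each index occurs at most $r^2$ times. Taking the first collision and every $r^2$-th one after it gives a common subsequence of $c$ and $c'$. By Lemma 8(a), the pair has at most $r^2\eta N=N$ collisions, of total length at most $Nw_K=n/r$.

Apply Lemma 9(a) to collision frames and Lemma 9(c) to the rest. The average of the $L+1$ scores is at most
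$$\kappa|y|+\binom{L+1}2\frac nr<\kappa|y|+\frac{\Delta n}2,$$
which contradicts (4).

**Lemma 10.** *For every message and every admissible attack that keeps $k$ symbols, the true outer codeword satisfies $S(c)\ge k-(c_0+1)n/r$ with probability $1-e^{-\Omega(n)}$, uniformly.*

*Proof.* Attach each kept symbol to its input position, the symbols of $v_i$ to position $i$, and those of $v_0$ to position 1. The *trace* of a block or cell is the interval of output positions attached to it. Call a block or cell *long* if its trace is more than $r$ times its own length. These notions do not depend on the private bits.

Let $\pi$ assign a frame to block $i$ if that block is not long and its trace contains the frame. A block receives at most $rB/w_K=r^2$ frames, so $\pi$ is an alignment.

In a frame assigned to a block with letter $j$, call a position *active* if its $(j-1)$-window lies in the trace of a single cell that is not long. Put $f(t)=Z-p$ at an active position, where $Z$ is the bit of that cell. Put $f(t)=0$ elsewhere.

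A kept symbol can be inactive for three reasons.

- It is not in a frame contained in one block's trace. This affects at most $Nw_K=n/r$ symbols.
- Its block or its cell is long. This affects at most $2|y|/r$ kept symbols.
- Its $(j-1)$-window crosses a boundary between cell traces. This affects at most $(B/T_j)w_{j-1}=B/r$ symbols per block.

The expectation of $f(t)y_t$ is $\sigma$ at an active kept position. It is zero at an inserted position, because the inserted symbol is fixed. Hence
$$\frac1\sigma\,\mathbb E\sum_tf(t)y_t\ge k-\frac{4(1+\gamma)n}r.\tag{6}$$

Let $W$ be a $j$-window in a frame assigned the letter $j$. A cell contributes at most $rT_j=w_j/r^2$ active positions to $W$. So $\sum_{t\in W}f(t)$ has mean zero and variance at most $w_j^2/r^2$, which gives
$$\mathbb E\Big|\sum_{t\in W}f(t)\Big|\le\frac{|W|}r.\tag{7}$$

On each such $W$, scale down the positive or the negative part of $f$ so that the sum becomes zero. The result is a $j$-proposal, and the $\ell_1$ change on $W$ is $|\sum_Wf|$. Therefore
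$$S(c)\ge U:=\frac1\sigma\Big(\sum_tf(t)y_t-\sum_W\Big|\sum_{t\in W}f(t)\Big|\Big).$$
By (6) and (7), $\mathbb EU\ge k-c_0n/r$. The $N$ blocks contribute independently to $U$, each by at most $2rB/\sigma$ in absolute value. Hoeffding's inequality completes the proof. ∎

Since $(c_0+1)/r\le\Delta/4$, Lemma 10 and (3) show that the true message satisfies (4) with probability $1-e^{-\Omega(n)}$. The rate is at least $\rho/B>0$.

**Efficiency.** Each $S_j(F)$ is a linear program of constant size. Call a letter $j$ *heavy* in $F$ if $S_j(F)\ge\theta|F|$. By Lemma 9(b), a frame has at most $1/(\theta^2\sigma)$ heavy letters. Writing them down frame by frame gives a word $v$ with $|v|\le AN$.

Suppose $c$ satisfies (4). Letters that are not heavy contribute at most $\theta|y|\le\Delta n/4$ to its score. So its optimal alignment uses heavy letters in at least $\Delta n/(4w_K)=\Delta rN/4$ frames. These belong to at least $\Delta N/(4r)\ge\eta N$ distinct blocks, so $\mathrm{LCS}(v,c)\ge\eta N$.

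Lemma 8(b) thus finds polynomially many codewords that include all those satisfying (4). Their scores are computed by dynamic programming over the frame, the block, and the number of frames already assigned to that block. ∎

## Appendix C: Proof of Lemma 8

This is the construction of [15], with the distance property recorded as well. Put $T=\lceil4A/\eta\rceil$ and $\xi=\eta/(4T)$. We use two known objects, both over alphabets of size independent of $N$.

- There is a string $u$ of length $N$, constructible in deterministic polynomial time, such that every monotone matching of $u$ with itself pairs unequal positions at most $\xi N$ times [13], [14].
- There is an explicit positive-rate code whose distinct words agree in at most $\eta N/2$ positions, with the following algorithm. Given $N$ lists of size at most $T$, it finds in polynomial time every codeword whose symbols lie in at least $\eta N/2$ of the corresponding lists. A low-rate Reed–Solomon code concatenated with a greedy inner code of logarithmic length and large distance has these properties (see [20]).

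For each word $e$ of the second code, take the codeword $((u_i,e_i))_{i\in[N]}$. A common subsequence of two distinct codewords pairs unequal positions at most $\xi N$ times and equal positions at most $\eta N/2$ times. This proves (a).

For (b), perform $T$ rounds. In each, find a longest common subsequence of $u$ and the first coordinates of the unused letters of $v$. Mark these letters used, and add their second coordinates to the lists of the matched positions. The lengths found are nonincreasing and sum to at most $AN$. So afterwards the unused letters have no common subsequence with $u$ longer than $AN/T\le\eta N/4$.

Fix a common subsequence of $v$ and a codeword, of length at least $\eta N$. At most $\eta N/4$ of its letters remain unused. In each round, those sent to a wrong position define a monotone matching of $u$ with itself. Hence at most $T\xi N=\eta N/4$ are sent to wrong positions in total. At least $\eta N/2$ lists contain the correct symbol, so the algorithm finds the codeword. ∎

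## Appendix D: Proof of Theorem 4

Let $\ell=\lceil\log(1/\epsilon)\rceil$, and set
$$H=4\ell,\quad b=2^{H-2},\quad u=8H\lceil\ln 2H\rceil,\quad V=5Hu,\quad Q=2V,\quad\Lambda=2Q^2V.$$
Put $\zeta=\epsilon/(600\Lambda H^2)$ and $t=\lceil\zeta n\rceil$. Since $\Lambda=O(\ell^6\log^3\ell)$, for small $\epsilon$ we have
$$\log(e/\zeta)\le3\ell/2,\qquad1/b\le\epsilon/(4\Lambda).\tag{8}$$

The receiver uses only the first $\lfloor\epsilon n\rfloor$ output symbols. We may therefore assume that the attack keeps a set $\mathcal K$ of exactly that size.

**Codebook.** There are $\lfloor2^{\ell t/2}\rfloor$ messages and $n^2$ keys. For each pair of a key and a message, draw an independent *template* as follows.

Cut $[n]$ into segments of length $b$. Independently, make each a *data segment* with probability $1/4$ and a *control segment* otherwise. In each data segment, choose $i,j$ independently and uniformly from $[H]$. Partition the segment by a *fine grid* of spacing $2^i$ and by a *coarse grid* of spacing $2^j$, with independent uniform offsets. We do not require $i\le j$. Give each coarse cell an independent uniform *label* $\lambda\in[Q]^H$.

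**Encoding.** Choose a key privately and uniformly. Encode it with the length-$n$ code of Theorem 1 for deletion fraction $1-2\epsilon/3$ and insertion fraction $\epsilon/3$. In the control segments of the template, send the corresponding symbols of this word.

In the data segments, give each fine cell a private uniform index $I\in[H]$. At each position, send an independent Bernoulli($\lambda_I/Q$) bit, where $\lambda$ is the label of its coarse cell and $I$ is the index of its fine cell.

**Decoding.** First decode the key. Cut the output into *chunks* of length $\Lambda$, and each chunk into $V$ *pieces* of length $2Q^2$. The *reading* of a piece is the integer nearest to $Q$ times its fraction of ones. A chunk *covers* a label if all $H$ entries of the label occur among its readings.

A template *matches* if there are $t$ chunks and $t$ coarse cells, both in increasing order, such that each chunk covers the label of the corresponding cell. The decoder outputs the unique message whose template matches under the decoded key, if there is one.

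Fix $\mathcal K$, the message and the key. We bound three errors on average over the templates.

**1) The key is decoded wrongly.** With probability $1-e^{-\Omega(n)}$, at most $0.3\epsilon n$ positions of $\mathcal K$ lie in data segments. Condition on the template and the data bits. For large $n$, the output then comes from the key's codeword by a fixed attack that keeps at least $2\epsilon n/3$ symbols and inserts at most $\epsilon n/3$. Theorem 1 makes this error exponentially small.

**2) A wrong template matches.** Such a template is independent of the output. A given chunk covers a given label with probability at most $(V/Q)^H=2^{-H}$. By (8), the template matches with probability at most
$$\binom nt^22^{-Ht}\le(e/\zeta)^{2t}2^{-4\ell t}\le2^{-\ell t}.$$
A union bound over the messages gives $2^{-\ell t/2}$.

**3) The true template does not match.** Regard chunks and pieces as sets of input positions. At most $n/b$ chunks meet more than one segment. By (8), at least $\epsilon n/(2\Lambda)$ chunks lie within a segment.

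Consider such a chunk, or one of its pieces, whose first and last positions differ by $d$. Define its *level* to be the integer $a\in[H]$ with $2d\le2^a<4d$. A randomly offset grid of spacing $2^a$ leaves it uncut with probability at least $1/2$.

Call a chunk *good* if it lies in a data segment whose $j$ equals its level, is uncut by the coarse grid, and covers the label of its coarse cell. We claim that each chunk within a segment is good with probability at least $1/(48H^2)$.

Some $5u$ of its pieces have a common level $a$. Select every fifth of these. The $u$ selected pieces are more than $2^a$ positions apart, so no cell of spacing $2^a$ meets two of them. Now impose the following conditions in turn.

- The segment is a data segment, $j$ is the chunk's level, and $i=a$. This has probability $1/(4H^2)$.
- The coarse grid leaves the chunk uncut. This has probability at least $1/2$.
- The fine grid leaves at least $u/4$ selected pieces uncut. Their expected number is at least $u/2$, so this has probability at least $1/3$.
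- The chunk covers its label. We show that this has probability at least $1/2$.

Given the grids and the label, the uncut selected pieces have independent indices and bits. By Chebyshev's inequality, each reads $\lambda_I$ with probability at least $1/2$, whatever its index $I$. A given entry of the label is therefore missed with probability at most
$$\Big(1-\frac1{2H}\Big)^{u/4}\le\frac1{2H}.$$
A union bound over the $H$ entries proves the claim.

The expected number of good chunks is thus at least $\epsilon n/(96\Lambda H^2)$. Segments contribute independently and by bounded amounts. So there are at least $3t$ good chunks with probability $1-e^{-\Omega(n)}$. Each spans more than a quarter of the coarse spacing, so a coarse cell contains at most three. The good chunks therefore occupy at least $t$ distinct cells, and the template matches.

**Fixing the templates.** For fixed $\mathcal K$ and message, consider the probability, over the private randomness, that one of the three errors occurs under a given key. It depends only on that key's templates. These $n^2$ probabilities are independent, and their means are $o(1)$ uniformly.

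By Hoeffding's inequality, their average exceeds its mean by $n^{-1/4}$ with probability at most $e^{-2n^{3/2}}$. A union bound over the $2^{O(n)}$ choices of $\mathcal K$ and the message yields fixed templates with $P_e\to0$. The rate is
$$\frac{\ell\zeta}2=\Omega\Big(\frac{\epsilon}{\ell^7\log^3\ell}\Big),$$
which exceeds $\epsilon/\log^8(1/\epsilon)$ for small $\epsilon$. ∎
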